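\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfu}{\mathsf{u}}
\newcommand{\sfv}{\mathsf{v}}
\newcommand{\sfw}{\mathsf{w}}
\newcommand{\hn}{\widehat{\nabla}}
\newcommand{\hdiv}{\widehat{\operatorname{div}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Disclination lines ending on a nematic--isotropic interface]{Disclination lines ending on a nematic--isotropic interface: derivation of the effective geometric motions}
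\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gradient flow of the Landau--De Gennes energy in three dimensions at the critical temperature, for configurations that contain both a nematic--isotropic interface and disclination lines. The lines may be closed or may end on the interface. We prove that, as the elastic coefficient tends to zero, the interface moves by mean curvature, the lines move by their curvature while their endpoints slide along the interface at a right angle, and the director solves the harmonic map heat flow with a Neumann condition. These motions are driven by energies of order $1$, $\ve|\log\ve|$ and $\ve$, respectively. The result holds as long as the two geometric flows are smooth, and the initial datum may be the discontinuous limiting configuration itself. The proof rests on a modulated energy whose weight vanishes on the lines, and on an estimate for the transition layer that takes the place of Modica's inequality.
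\end{abstract}

\maketitle

\section{Introduction}

The molecules of a nematic liquid crystal share a preferred axis. This axis cannot always be chosen continuously: samples are often crossed by thin threads, called disclination lines, around which it turns by the angle $\pi$. The Landau--De Gennes theory \cite{dGP} describes these defects, and also the isotropic phase in which no axis is preferred, by one order parameter with values in
\[
\Q=\{Q\in\R^{3\times3}: Q=Q^T,\ \tr Q=0\}.
\]
On a smooth bounded domain $\Omega\subset\R^3$ the energy has the density
\[
e_\ve=\frac\ve2|\nabla Q|^2+\frac1\ve F(Q),\qquad F(Q)=\frac a2|Q|^2-\frac b3\tr Q^3+\frac c4|Q|^4 .
\]
The two phases coexist at the critical temperature, where $a,b,c>0$ and $b^2=27ac$. After rescaling $Q$ and $\ve$ we may then assume that
\begin{equation}\label{F}
F(Q)=\tfrac12|Q|^2-\sqrt6\,\tr Q^3+\tfrac12|Q|^4 .
\end{equation}
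This function is non-negative. It vanishes at the isotropic state $0$ and on the nematic manifold
\[
\N=\Big\{\sqrt{3/2}\,\big(n\otimes n-\tfrac13I_3\big): n\in\mathbb S^2\Big\}\cong\mathbb{RP}^2,
\]
which lies in the unit sphere of $\Q$. We are interested in the limit $\ve\downarrow0$ of the gradient flow
\begin{equation}\label{flow}
\p_tQ_\ve=\Delta Q_\ve-\ve^{-2}\nabla F(Q_\ve)\ \text{ in }\Omega\times(0,T),\qquad Q_\ve=0\ \text{ on }\p\Omega,\qquad Q_\ve(\cdot,0)=Q_\ve^{in},
\end{equation}
where $\nabla F$ is the gradient of $F$ in $\Q$.

Three energies of different size are present. An interface between the phases costs an energy of order $1$, a disclination line costs $\ve|\log\ve|$, and a smooth distortion of the director costs $\ve$. Laux and Liu \cite{LL} derived the limit of \eqref{flow} when the middle term is absent: the interface moves by mean curvature and the director solves the harmonic map heat flow with a Neumann condition. They assume that the energy in excess of the surface energy is $O(\ve)$, which excludes disclinations.

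Our main result, Theorem \ref{main}, treats all three energies together. The interface again moves by mean curvature. The disclination lines move by their curvature. A line that reaches the interface meets it orthogonally, and its endpoint slides freely along the moving surface. Away from the lines the director solves the harmonic map heat flow with a Neumann condition.

The proof has two main steps.

(i) We multiply the modulated energy density of \cite{FLS,LL} by a weight $\eta$ that equals half the squared distance to the lines near them. This weight was used for Ginzburg--Landau filaments by Lin \cite{Lin} and Jerrard--Soner \cite{JS}; see also \cite{AS}. If the lines stay away from the interface, the two computations do not interact. At a sliding endpoint they are in conflict, because on the interface $\p_t\eta$ is only of order $\sqrt\eta$. The conflict leaves a term that contains the discrepancy between the gradient part and the potential part of the energy. It is linear in the deviation from the optimal profile, so the weighted energy does not control it.

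(ii) For the scalar Allen--Cahn equation one would now use Modica's inequality \cite{Mod}, which is not available for \eqref{flow}. We prove a substitute, Proposition \ref{slab}. In a thin neighborhood of the interface, the energy of the \emph{tangential} derivatives is bounded, up to $O(\ve)$, by the failure of $Q_\ve$ to be an optimal profile in the \emph{normal} direction. The weighted computation produces this last quantity with a good sign and without weight, and the estimate closes. Proposition \ref{slab} is a relative of the Caccioppoli inequality for the tilt excess, whose known diffuse version \cite{KW} relies on Modica's inequality.

\section{Main results}\label{sec:main}

Let $I_t$, $t\in[0,T]$, be a smooth mean curvature flow of closed surfaces, and let $\Omega^+(t)\Subset\Omega$ be the open set bounded by $I_t$. We write $\chi$ for its characteristic function and $d(x,t)$ for the signed distance to $I_t$, positive in $\Omega^+(t)$. Fix $\delta_0\in(0,1/8)$ such that $d$ is smooth on $\{|d|\le4\delta_0\}\subset\Omega$, and put $\nu=\nabla d$ and $V=-\p_td$ there. The law of motion is
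\begin{equation}\label{mcf}
V+\Delta d=0\qquad\text{on }I_t .
\end{equation}

Let $\Gamma_t\subset\overline{\Omega^+(t)}$ be a family of compact embedded curves with finitely many components, smooth in space and time up to the endpoints. Denoting by $k$ the curvature vector, we assume that
\begin{equation}\label{csf}
\text{the normal velocity of $\Gamma_t$ is $k$},\qquad \p\Gamma_t=\Gamma_t\cap I_t,\qquad \Gamma_t\perp I_t\ \text{ at }\p\Gamma_t .
\end{equation}
Closed components are allowed. We set $r(x,t)=\dist(x,\Gamma_t)$.

Let $\theta$ be a smooth even function, non-increasing on $[0,\infty)$, with $\theta=1$ on $[-1,1]$ and $\theta=0$ outside $(-2,2)$. Following \cite{FLS,LL}, we define the modulated energy density by
\begin{equation}\label{m}
m_\ve=e_\ve-\xi\cdot\nabla\psi_\ve,\qquad \psi_\ve=\tfrac12|Q_\ve|^2-\tfrac13|Q_\ve|^3,\qquad \xi=\theta_0(d)\nu,
\end{equation}
where $\theta_0(s)=(1-s^2)\theta(s/\delta_0)$. It is non-negative. The function $\psi_\ve$ equals $0$ in the isotropic phase and $\sigma:=1/6$ in the nematic phase. Throughout,
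\[
L=|\log\ve|,\qquad \kappa=\ve^{19/20}.
\]
We assume that $Q^{in}_\ve\in H^1_0(\Omega;\Q)$, that $|Q^{in}_\ve|\le1$, and that at $t=0$, with $c_1$ independent of $\ve$,
\begin{subequations}\label{data}
\begin{gather}
|Q_\ve^{in}|+\ve|\nabla Q^{in}_\ve|\le\ve^2\quad\text{on }\{d\le-\kappa\},\label{data1}\\
\int_\Omega m_\ve\,dx+\int_{\Omega^+(0)}(1-|Q_\ve^{in}|)\,dx\le c_1\kappa,\qquad\int_\Omega r^2m_\ve\,dx\le c_1\ve .\label{data2}
\end{gather}
\end{subequations}
These conditions leave room for the energy $\ve L$ of the lines, and they prescribe no structure for the defect cores.

We call a component $\Gamma'$ of $\Gamma_t$ a \emph{half-integer line} of a map $N\in H^1_{loc}(\Omega^+(t)\setminus\Gamma_t;\N)$ if, near each interior point of $\Gamma'$, the map $N$ is non-contractible on almost every small circle that is centered on $\Gamma'$ and lies in a normal plane.

\begin{theorem}\label{main}
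Assume \eqref{mcf}, \eqref{csf} and \eqref{data}, and let $Q_\ve$ solve \eqref{flow}. Then the following hold.
\begin{itemize}
\item[(i)] For all small $\ve$ and all $t\in[0,T]$, with $C$ independent of $\ve$,
\begin{equation}\label{mainest}
\int_\Omega r^2m_\ve\,dx\le C\ve,\qquad \int_\Omega|\psi_\ve-\sigma\chi|\,dx\le C\kappa .
\end{equation}
\item[(ii)] Along a subsequence, $Q_\ve\to\chi N$ in $C([0,T];L^2(\Omega))$. The map $N$ takes values in $\N$ and satisfies
\[
\sup_{t\in[0,T]}\int_{\Omega^+(t)}r^2|\nabla N|^2\,dx+\int_0^T\!\!\int_{\Omega^+(t)}r^2|\p_tN|^2\,dx\,dt<\infty .
\]
For all $\Phi\in C^1(\overline\Omega\times[0,T];\R^{3\times3})$ vanishing near $\bigcup_t\Gamma_t\times\{t\}$,
\begin{equation}\label{hmf}
\int_0^T\!\!\int_{\Omega^+(t)}\Big([\p_tN,N]:\Phi+\sum_{i=1}^3[\p_iN,N]:\p_i\Phi\Big)dx\,dt=0,
\end{equation}
where $[\cdot,\cdot]$ is the commutator.
\item[(iii)] Let $\Gamma'_0$ be a half-integer line of $N(\cdot,0)$ and let $t\in(0,T]$. Then the corresponding component $\Gamma_t'$ is a half-integer line of $N(\cdot,t)$. Along the subsequence, every point of $\Gamma'_t$ is a limit of points at which the two largest eigenvalues of $Q_\ve(\cdot,t)$ coincide, and
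\begin{equation}\label{lower}
\liminf_{\ve\to0}\frac1{\ve L}\int_\Omega\phi\,m_\ve\,dx\ge\frac{3\pi}4\int_{\Gamma'_t}\phi\,d\HH^1\qquad\text{for all }0\le\phi\in C(\overline\Omega).
\end{equation}
\item[(iv)] Suppose that all components of $\Gamma_0$ are half-integer lines of $N(\cdot,0)$, and that
\begin{equation}\label{sharpdata}
\int_\Omega m_\ve(\cdot,0)\,dx\le\Big(\frac{3\pi}4\HH^1(\Gamma_0)+o(1)\Big)\ve L .
\end{equation}
Then along the subsequence, for every $t\in(0,T]$,
\[
\frac{m_\ve(\cdot,t)}{\ve L}\,dx\ \rightharpoonup\ \frac{3\pi}4\,\HH^1|_{\Gamma_t}\qquad\text{as measures on }\overline\Omega .
\]
\end{itemize}
\end{theorem}

\begin{remark}
The test functions in \eqref{hmf} need not vanish on $I_t$. As in \cite{LL}, the identity is therefore the weak form of the harmonic map heat flow into $\N$ together with the condition $\p_\nu N=0$ on $I_t\setminus\Gamma_t$. By \eqref{mainest}, the Dirichlet energy of $Q_\ve$ stays bounded on compact subsets of $\Omega^+(t)\setminus\Gamma_t$, so no energy of logarithmic order is found there. The theorem does not go past a singularity of $I_t$ or $\Gamma_t$, such as a reconnection of lines, and it does not assert that $N$ is unique.
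\end{remark}

The limit of systems like \eqref{flow} was found formally by Rubinstein, Sternberg and Keller \cite{RSK}. For the nematic--isotropic transition it was justified by Fei, Wang, Zhang and Zhang \cite{FWZZ} with matched expansions, and by Laux and Liu \cite{LL}, whose work is the closest to ours. Other potentials with two manifolds of wells are treated in \cite{FLWZ,Liu,XW}. In all these results the limit has finite Dirichlet energy in each phase. For the complex Ginzburg--Landau equation, which has filaments but no interface, motion by curvature was proved in \cite{Lin,JS} while the flow is smooth, and by Bethuel, Orlandi and Smets \cite{BOS} for all times. Line defects of Landau--De Gennes minimizers below the critical temperature were analyzed by Canevari \cite{Can}, and laws for their velocity are derived formally in \cite{SV}. We are not aware of an earlier convergence result in which a flow of codimension two has its free boundary on a diffuse interface.

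We turn to the initial data. Every configuration with the natural singularity along $\Gamma_0$ is admissible, and it need not be smoothed or otherwise adapted to $\ve$.

\begin{prop}\label{propdata}
Let $N^{in}\in C^1(\overline{\Omega^+(0)}\setminus\Gamma_0;\N)$ satisfy $|\nabla N^{in}|\le C/r$.
\begin{itemize}
\item[(a)] There are data $Q_\ve^{in}$ that satisfy \eqref{data} and converge to $\chi N^{in}$ in $L^2(\Omega)$. If $r^2|\nabla N^{in}|^2\to3/4$ as $r\to0$, they also satisfy \eqref{sharpdata}.
\item[(b)] Let $Q_\ve$ solve \eqref{flow} with the $\ve$-independent datum $\chi N^{in}$. There is a constant $K$ such that $Q_\ve(\cdot,K\ve^2L)$ satisfies \eqref{data} and converges to $\chi N^{in}$ in $L^2(\Omega)$. Hence Theorem \ref{main} applies to $Q_\ve(\cdot,K\ve^2L+t)$.
\end{itemize}
\end{prop}

For example, let $\Gamma_0$ be the zero set of a smooth map $v:\overline{\Omega^+(0)}\to\mathbb C$ for which $0$ is a regular value. The director $(\cos\frac12\arg v,\sin\frac12\arg v,0)$ defines such a map $N^{in}$, and all its lines are half-integer. The additional condition in (a) holds if $\nabla v$ is conformal on the normal planes of $\Gamma_0$.

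Section \ref{sec:pre} collects preliminaries and proves Proposition \ref{propdata}. In Section \ref{sec:mod} we differentiate the modulated energy and locate the transition layer. Section \ref{sec:slab} contains the estimate near the interface, and Section \ref{sec:weight} the weighted inequality. In Section \ref{sec:conv} we pass to the limit and complete the proof of Theorem \ref{main}.

\section{Preliminaries}\label{sec:pre}

From now on $\ve$ is small, and we mostly drop it from $Q_\ve,e_\ve,m_\ve,\psi_\ve$. The constants $C,c>0$ do not depend on $\ve$ or $t$. An integral without a domain is taken over $\Omega$, and $A:B$ is the scalar product in $\Q$.

Write $Q=\rho\,\omega$ with $\rho=|Q|$. Then
\[
F(Q)=f(\rho)+F_b(Q),\qquad f=\tfrac12W^2,\qquad W(\rho)=\rho(1-\rho),\qquad F_b(Q)=\rho^3-\sqrt6\tr Q^3 .
\]
The eigenvalues of $\omega$ are $\sqrt{2/3}\cos(\phi+2\pi j/3)$ with $\phi\in[0,\pi/3]$. We have $F_b=\rho^3(1-\cos3\phi)$ and $\dist(\omega,\N)=2\sin(\phi/2)$, so that
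\begin{equation}\label{Fb}
c\rho^3\dist^2(\omega,\N)\le F_b(Q)\le C\rho^3\dist^2(\omega,\N).
\end{equation}
If $N\in\N$, $P\perp N$ and $q\in\R$, with $|q|,|P|\le1$, direct differentiation gives
\begin{equation}\label{hess}
\nabla F(qN+P)=f'(q)N+H(q)P+O(|P|^2).
\end{equation}
Here $H(q)$ is a symmetric operator on $N^\perp$ with eigenvalues $1-3q+2q^2=f'(q)/q$ and $1+6q+2q^2$. The optimal profile is $\gamma(z)=(1+e^{-z})^{-1}$. We shall use
\[
\gamma'=W(\gamma),\qquad\gamma''=f'(\gamma),\qquad f''=1-6W .
\]

In $\{|d|\le4\delta_0\}$ we have $\p_\nu\nu=0$, $\p_\nu V=0$ and $\p_t\nu=-\nabla V$. By \eqref{mcf},
\[
\alpha:=\Delta d+V=O(|d|).
\]
A superscript $\top$ denotes the part of a vector orthogonal to $\nu$. Let $B=\theta(d/2\delta_0)V\nu$ and $D_t=\p_t+B\cdot\nabla$. Let $p(Q)=(1-|Q|)Q$, which is the gradient of $\frac12|Q|^2-\frac13|Q|^3$ and has a locally Lipschitz derivative. We introduce
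\begin{equation}\label{abc}
\sfa=\sqrt\ve\,\p_\nu Q,\qquad\sfb=\frac{p(Q)}{\sqrt\ve},\qquad\sfc=\sfa-\sfb,\qquad\sfw=\sqrt\ve\,\nabla^\top Q,\qquad\sfv=\sqrt\ve\,D_tQ .
\end{equation}
Then $|\nabla\psi|\le e$, $\p_\nu\psi=\sfa:\sfb$, and
\begin{equation}\label{ehat}
\hat e:=e-\p_\nu\psi=\tfrac12|\sfw|^2+G,\qquad G:=\tfrac12|\sfc|^2+\frac{F_b}\ve,\qquad e-|\sfa|^2=\hat e-\sfa:\sfc .
\end{equation}
Thus $G$ measures how far $Q$ is from an optimal profile in the normal direction, and $\sfa:\sfc$ is essentially the discrepancy. Since $m=\theta_0\hat e+(1-\theta_0)e$ and $\hat e\le2e$,
\begin{equation}\label{coerc}
d^2e\le Cm\ \text{ in }\Omega,\qquad \hat e\le Cm\ \text{ in }\{|d|\le4\delta_0\}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{propdata}]
(a) Let $S(d)=(\gamma(d/\ve-3L)-\gamma(-3L))^+$, which vanishes for $d\le0$, and put $Q^{in}_\ve=S(d)\min(1,r/\ve)N^{in}$. Where $r\le\ve$ we have $m\le C/\ve$. Where $r>\ve$, the density $m$ is the sum of $\frac\ve2S^2|\nabla N^{in}|^2$ and
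\[
\frac{\theta_0}{2\ve}\big(\ve S'-W(S)\big)^2+(1-\theta_0)\Big(\frac\ve2S'^2+\frac{f(S)}\ve\Big).
\]
The last expression has integral $O(\ve^2L^2)$, because $|\ve S'-W(S)|\le\ve^3$ and $1-\theta_0\le Cd^2$. Hence
\[
\int m\le\frac\ve2\int_{\Omega^+(0)\cap\{r>\ve\}}|\nabla N^{in}|^2+C\ve\le C\ve L,\qquad \int r^2m\le C\ve .
\]
Also $\int_{\Omega^+(0)}(1-|Q^{in}_\ve|)\le C\ve L$. All the claims follow.

(b) We have $|Q|\le1$, as in Lemma \ref{maxpr} below. Fix $x_0$ and use the variables $x=x_0+\ve y$, $t=\ve^2s$, with $0\le s\le KL$. By the maximum principle, two solutions bounded by $1$ that have the same initial values on $\{|y|\le L^2\}$ differ there by at most $Ce^{Cs-L^2/2}\sum_i\cosh y_i$. At $s=KL$ they therefore differ by $O(\ve^3)$ in $C^1(\{|y|\le1\})$. Comparing with the zero solution gives \eqref{data1}, and $m\le C\ve^5$ where $d\le-\ve L^2$. For the other points $x_0$ we may change the datum outside the ball and solve in $\R^3$.

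In the tube $\{r\le\ve^{49/50}\}$ we use $m\le C/\ve$. This contributes $O(\ve^{24/25})$ to $\int m$ and $o(\ve)$ to $\int r^2m$. Now let $r_0=r(x_0)\ge\ve^{49/50}$ and $\lambda=C\ve L^4/r_0$ with $C$ large, so that $\lambda L\to0$. Let $N_0$ be the value of $N^{in}$ at the point of $\overline{\Omega^+(0)}$ nearest to $x_0$.

\emph{Case 1: $d(x_0)\ge\ve L^2$.} Compose the datum with the projection onto the ball. It is then $\N$-valued, within $\lambda$ of $N_0$, and has Lipschitz constant $C\ve/r_0$ in $y$. Since $\nabla^2F(N_0)\ge0$, we have $(\p_s-\Delta)|Q-N_0|\le C|Q-N_0|^2$, and so $|Q-N_0|\le2\lambda$. It follows that
\[
(\p_s-\Delta)|\nabla_yQ|\le C\lambda|\nabla_yQ|,\qquad(\p_s-\Delta)F(Q)\le-cF(Q)+C|\nabla_yQ|^2 .
\]
Hence $|\nabla_yQ|^2+F(Q)\le C\ve^2/r_0^2$. This gives $m\le C\ve/r_0^2$ and $1-|Q|\le C\ve/r_0$ at $x_0$.

\emph{Case 2: $|d(x_0)|\le\ve L^2$.} Let $z=d(x_0)/\ve+\nu(x_0)\cdot y$, and replace the datum outside the ball by $\mathbf 1_{\{z>0\}}N_0$. Write $Q=qN_0+P$ with $P\perp N_0$. Initially,
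\[
|P|\le\lambda q,\qquad(1-\lambda)\mathbf 1_{\{z>\lambda\}}\le q\le\mathbf 1_{\{z>-\lambda\}} .
\]
Let $\mu(s)=\lambda+K_1\lambda^2s\le2\lambda$ and $v=|P|-\mu q$. By \eqref{hess} and Kato's inequality,
\[
(\p_s-\Delta)v\le-(1-3q+2q^2)v+9q^-|P|+C|P|^2-K_1\lambda^2q ,
\]
where $q^-=\max(-q,0)$. On $\{v>0\}$ we have $q^-\le v/\lambda$ and $|P|^2\le2v^2+8\lambda^2q^2$. For a large constant $K_1$ the right-hand side is therefore at most $Cv/\lambda$ there. Thus $v\le0$. So $|P|\le2\lambda$ and $|\p_sq-\Delta q+f'(q)|\le C\lambda^2$.

Let $U(z,s)$ solve $\p_sU=\p_z^2U-f'(U)$ with datum $\mathbf 1_{\{z>0\}}$. The function $\p_zU-W(U)$ solves a homogeneous linear parabolic equation. Approximating the datum by steep copies of $\gamma$, we find $\p_zU\ge W(U)$. Since $f''=1-6W$, the functions $U(z\pm\lambda(1+6s),s)\pm\lambda$ are then upper and lower barriers for $q$. By the theorem of Fife and McLeod \cite{FM}, a solution of this bistable equation with values in $[0,1]$ and limits $0$ and $1$ at $\mp\infty$ converges to a translate of $\gamma$, uniformly and exponentially fast. By symmetry the translate is $\gamma$ itself.

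Choose $K$ so large that $|U-\gamma|\le\ve$ for $s\ge KL-1$. Then $|Q-\gamma(z)N_0|\le CL\lambda$ for $KL-1\le s\le KL$. By interior estimates the same bound holds for the $y$-gradient of this difference at $s=KL$. By \eqref{ehat} and \eqref{Fb},
\[
m\le\hat e+Cd^2e\le C\ve L^{10}/r_0^2\qquad\text{at }x_0 .
\]

The points of Case 2 fill a set of thickness $2\ve L^2$. Integrating the above bounds gives \eqref{data2}. The convergence in $L^2$ follows from Case 1 and \eqref{data1}.
\end{proof}

We now assume \eqref{data}, and introduce the intermediate length
\begin{equation}\label{ell}
\ell=\ve^{1/10},\qquad\text{so that}\quad\sqrt\ell\,\kappa=\ve,\quad\kappa^{3/2}\ell^{-3}\le\ve\ell .
\end{equation}
The next lemma says that the nematic phase cannot run ahead of $I_t$. The barrier is the classical one for the scalar equation, cf.\ \cite{XC}.

\begin{lemma}\label{maxpr}
We have $|Q|\le1$, and $|\nabla^jQ|\le C_j\ve^{-j}$ for $t\ge\ve^2$. Moreover,
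\begin{equation}\label{iso}
\int_{\{d<0\}}\psi\le C\kappa,\qquad|Q|+\ve|\nabla Q|\le C\ve^2\quad\text{on }\{d\le-\ell/4\}.
\end{equation}
\end{lemma}

\begin{proof}
Where $Q\ne0$,
\[
\mathcal L\rho:=\p_t\rho-\Delta\rho+\ve^{-2}f'(\rho)=-\rho|\nabla\omega|^2-\frac{3F_b}{\ve^2\rho}\le0 .
\]
So $\rho\le1$, and the derivative bounds follow from parabolic estimates at scale $\ve$.

Let $\bar d$ be smooth, equal to $d$ where $|d|\le\delta_0$, and of the sign of $d$ with $|\bar d|\ge\delta_0$ elsewhere. By \eqref{mcf}, $|\p_t\bar d-\Delta\bar d|\le C_1|\bar d|$. Put
\[
\mu(t)=2\kappa e^{(C_1+1)t},\qquad z=(\bar d+\mu)/\ve,\qquad\bar\rho=\gamma(z)+\ve^2 .
\]
The term containing $1-|\nabla\bar d|^2$ in $\mathcal L\bar\rho$ is exponentially small, and we obtain
\[
\ve\mathcal L\bar\rho\ge\gamma'(z)\big(\mu'-C_1\mu-C_1\ve|z|-6\ve\big)+\ve/2 .
\]
Either the bracket is non-negative, or $|z|\ge c\kappa/\ve$ and the first term is negligible. So $\mathcal L\bar\rho>0$. By \eqref{data1}, $\rho\le\bar\rho$ initially, and hence for all times. In particular $|Q|\le2\ve^2$ on $\{d\le-C\kappa\}$. This and local gradient estimates, with \eqref{data1} near $t=0$, give \eqref{iso}.
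\end{proof}

\section{The modulated energy inequality}\label{sec:mod}

The stress tensor $\mathbb T_{ij}=e\,\delta_{ij}-\ve\,\p_iQ:\p_jQ$ satisfies $\sum_i\p_i\mathbb T_{ij}=-\ve\,\p_tQ:\p_jQ$. So for every compactly supported vector field $X$,
\begin{equation}\label{stress}
\int\nabla X:\mathbb T=\int\ve\,\p_tQ:(X\cdot\nabla Q).
\end{equation}
The following identity is a weighted form of the computation in \cite{FLS,LL}. We prove it at the end of the section.

\begin{lemma}\label{identity}
Let $\eta(x,t)$ be smooth and constant near $\p\Omega$. Let $X(x,t)$ be a smooth vector field with compact support in $\Omega$, and let $\vartheta=\vartheta(d)$ be smooth and vanish for $|d|\ge2\delta_0$. Put
\[
Y=X+\nabla\eta,\qquad\beta=X\cdot\nu-\eta V,\qquad Z=\p_\nu X+\eta\nabla V-(X\cdot\nabla)\nu+X\Delta d .
\]
Then
\begin{equation}\label{id}
\frac d{dt}\int\eta\,(e-\vartheta\,\p_\nu\psi)=\int\big((1-\vartheta)\mathcal B+\vartheta\,\mathcal I+\vartheta'\mathcal J\big),
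\end{equation}
where $\mathcal J=\eta D_t\psi+X^\top\cdot\nabla\psi$ and
\begin{align}
\mathcal B&=e\,\p_t\eta+\nabla X:\mathbb T-\ve\eta|\p_tQ|^2-\ve\,\p_tQ:(Y\cdot\nabla Q),\label{B}\\
\mathcal I&=(\p_t\eta+\dv X)\hat e-\sum_{i,j}\p_iX_j\,\sfw_i:\sfw_j-Z^\top\cdot(\sfc:\sfw)\nonumber\\
&\quad+(V\beta-\p_\nu\beta)\,\sfa:\sfc+\alpha\beta\,\sfa:\sfb+(\alpha X^\top-\nabla^\top\beta)\cdot(\sfa:\sfw)\label{I}\\
&\quad-\eta|\sfv|^2+\sfv:\big((\eta V-\p_\nu\eta)\sfc+\eta\alpha\sfb-\beta\sfa-Y^\top\cdot\sfw\big).\nonumber
\end{align}
\end{lemma}

Without a weight we recover the inequality of \cite{LL}.

\begin{prop}\label{unweighted}
We have $\frac d{dt}\int m+\frac12\int|\sfv|^2\le C\int m$. Consequently
\begin{equation}\label{unw}
\sup_t\int m+\int_0^T\!\!\int|\sfv|^2\le C\int m(\cdot,0)\le C\kappa,\qquad\sup_t\int e+\int_0^T\!\!\int\ve|\p_tQ|^2\le C .
\end{equation}
\end{prop}

\begin{proof}
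Take $\eta=1$, $X=B$ and $\vartheta=\theta_0$. On the support of $\theta_0$ we have $\beta=0$ and $X^\top=Y^\top=0$. Hence
\[
\mathcal I\le-\tfrac34|\sfv|^2+C(\hat e+d^2e),\qquad\mathcal B\le-\tfrac34|\sfv|^2+Ce,\qquad|\theta_0'\mathcal J|\le\tfrac14|\sfv|^2+Cd^2e .
\]
The inequality follows from \eqref{coerc} and $1-\theta_0\le Cd^2$. For the last bound in \eqref{unw}, use $\int e=\int m-\int\psi\dv\xi$ and $\p_tQ=D_tQ-B\cdot\nabla Q$.
\end{proof}

Next we express the discrepancy through the normal stress. For $0<\lambda\le\delta_0/2$ let
\[
\theta_\lambda=\theta(d/\lambda),\qquad H_\lambda=\sup_t\int\min(d^2,\lambda^2)\,e .
\]
By \eqref{coerc} and \eqref{unw}, $H_\lambda\le C\kappa$.

\begin{lemma}\label{normalstress}
Let $g(x,t)$ be smooth on $\{|d|\le2\delta_0\}$ with $\p_\nu g=0$. Then for all $t\le T$,
\[
\Big|\int_0^t\!\!\int g\,\theta_\lambda\,(\hat e-\sfa:\sfc)\Big|\le C\|g\|_{C^1}\sqrt{\kappa H_\lambda}.
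\]
\end{lemma}

\begin{proof}
Let $\Theta=\int_0^d\theta(s/\lambda)\,ds$, so that $|\Theta|\le2\min(|d|,\lambda)$. Apply \eqref{stress} with $X=g\,\Theta\,\theta(d/\delta_0)\nu$. On $\{|d|\le\delta_0\}$, the integrand on the left minus the integrand on the right is
\[
g\theta_\lambda(e-|\sfa|^2)+\Theta\Big(gV(|\sfa|^2-e)+g\alpha e-g\sum_{i,j}\p_{ij}d\;\sfw_i:\sfw_j-\nabla g\cdot(\sfa:\sfw)-g\,\sfv:\sfa\Big).
\]
By \eqref{ehat} and \eqref{coerc}, the second summand is bounded by $C\|g\|_{C^1}|\Theta|\sqrt e\,(\sqrt m+|\sfv|)$. On $\{|d|\ge\delta_0\}$, where $e\le Cm$, this bound holds for the whole difference. The claim follows from \eqref{ehat}, \eqref{unw} and the Cauchy--Schwarz inequality.
\end{proof}

The bound \eqref{unw} alone would allow the layer to be displaced by $\sqrt\kappa$. We need to know that it is displaced much less on average, and that it is essentially confined to $\{|d|\le\ell/4\}$.

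\begin{lemma}\label{location}
For all $t\in[0,T]$,
\begin{equation}\label{loc}
\int|\psi-\sigma\chi|\le C\kappa,\qquad\int_{\{|d|\ge\ell/4\}}|\psi-\sigma\chi|\le C\ve\ell,\qquad H_\ell\le C\ell\kappa .
\end{equation}
\end{lemma}

\begin{proof}
We shall use repeatedly that a Lipschitz field $X$ with compact support and $X\cdot\nu=0$ on $I_t$ satisfies
\begin{equation}\label{ibp}
\int X\cdot\nabla\psi=-\int(\psi-\sigma\chi)\dv X .
\end{equation}

Let $\mathcal V(t)=\int(\sigma\chi-\psi)$. Since $0\le\psi\le\sigma$, Lemma \ref{maxpr} gives $\int|\psi-\sigma\chi|\le\mathcal V+C\kappa$. By \eqref{data2}, $\mathcal V(0)\le C\kappa$. As $D_t\chi=0$,
\[
\mathcal V'=-\int\sfb:\sfv+\int(\sigma\chi-\psi)\dv B .
\]
Take $\lambda=\delta_0/2$. Then $|\sfb-\theta_\lambda\sfa|^2\le Cm$, so we may replace $\sfb$ by $\theta_\lambda\sfa$ with an error $C\int(m+|\sfv|^2)$. By \eqref{stress} with $X=\theta_\lambda\nu$ and by \eqref{ehat},
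\begin{align*}
\int\theta_\lambda\,\sfa:\sfv&=\int\theta_\lambda\big(e\Delta d+V|\sfa|^2\big)+O\Big(\int m\Big)\\
&=\int\theta_\lambda V(\sfa:\sfc-\hat e)+\int\theta_\lambda\alpha\,\p_\nu\psi+O\Big(\int m\Big).
\end{align*}
The time integral of the first term on the last line is $O(\kappa)$ by Lemma \ref{normalstress}. The second term is at most $C\int|\psi-\sigma\chi|$ in modulus, by \eqref{ibp}. Hence
\[
\int|\psi-\sigma\chi|(t)\le C\kappa+C\int_0^t\!\!\int|\psi-\sigma\chi|,
\]
and Gronwall's inequality gives the first bound.

For the second bound, the set $\{d\le-\ell/4\}$ is handled by \eqref{iso}. Where $\rho\ge1/4$ we have $\sigma-\psi\le CF$, and $\int_{\{d\ge\ell/4\}}F\le C\ve\kappa\ell^{-2}$ by \eqref{coerc}. It remains to estimate the measure of $\{d\ge\ell/4,\ \rho\le1/4\}$. Let $\zeta(d)$ increase linearly from $0$ at $d=\ell/8$ to $1$ at $d=\ell/4$, and be constant otherwise. The function $v=\zeta\,(\sigma/2-\psi)^+$ is at least $c$ on the set in question, and
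\[
\|v\|_{L^{3/2}}\le C\|\nabla v\|_{L^1}\le C\int_{\{d\ge\ell/8\}}e+\frac C\ell\int|\psi-\sigma\chi|\le C\kappa\ell^{-2}.
\]
So the measure is at most $C\kappa^{3/2}\ell^{-3}\le C\ve\ell$.

For the third bound, write $e=m+\xi\cdot\nabla\psi$ and apply \eqref{ibp} to $X=\min(d^2,\ell^2)\xi$, whose divergence is $O(\ell)$.
\end{proof}

We record the consequences that will be used below. By Lemma \ref{normalstress}, \eqref{loc} and \eqref{ell}, for fixed $g$ with $\p_\nu g=0$,
\begin{equation}\label{S}
\int_0^t\!\!\int g\,\theta_\ell\,\sfa:\sfc=\int_0^t\!\!\int g\,\theta_\ell\,\hat e+O(\ve).
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{R}
\int_{\{|d|\le2\ell\}}\mathcal R\le C\ve,\qquad\text{where }\mathcal R:=|d|\sqrt{e\hat e}+d^2e .
\end{equation}
For a fixed smooth $\phi$, the field $\phi(\xi-\theta_\ell\nu)$ vanishes on $I_t$. Its divergence is $O(\ell)$ on $\{|d|\le\ell\}$ and $O(1/\ell)$ elsewhere. So by \eqref{ibp} and \eqref{loc},
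\begin{equation}\label{equiv}
\int\phi\,m=\int\phi\,(e-\theta_\ell\p_\nu\psi)+O(\ve)=\int\phi\,\big(\theta_\ell\hat e+(1-\theta_\ell)e\big)+O(\ve).
\end{equation}
Finally, let $\eta$ and $X$ be fixed. On the support of $\theta'(d/\ell)$ we may replace $\psi$ by $\psi-\sigma\chi$ in $\mathcal J$. We integrate by parts in space and time, using $D_td=X^\top\cdot\nabla d=0$ and \eqref{loc}, and obtain
\begin{equation}\label{J}
\Big|\int_0^t\!\!\int\ell^{-1}\theta'(d/\ell)\,\mathcal J\Big|\le C\ve .
\end{equation}

\begin{proof}[Proof of Lemma \ref{identity}]
Since $\p_te=\sum_i\p_i(\ve\,\p_tQ:\p_iQ)-\ve|\p_tQ|^2$, identity \eqref{stress} gives $\frac d{dt}\int\eta e=\int\mathcal B$. A curl is orthogonal to gradients, so
\[
-\frac d{dt}\int\eta\vartheta\,\p_\nu\psi=\int\Big(\dv(\eta\vartheta\nu)\,\p_t\psi-\p_t(\eta\vartheta\nu)\cdot\nabla\psi+\operatorname{curl}(X\times\vartheta\nu)\cdot\nabla\psi\Big).
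\]
The terms in which $\vartheta$ is differentiated add up to $\vartheta'\mathcal J$. The others add up to $\vartheta\,\mathcal C$, where
\[
\mathcal C=(\eta\Delta d+\p_\nu\eta)\,\p_t\psi-(\p_t\eta+\dv X)\,\p_\nu\psi+Z\cdot\nabla\psi .
\]
We must show that $\mathcal B+\mathcal C=\mathcal I$. We have $\sqrt\ve\,\p_tQ=\sfv-V\sfa$, $\Delta d=\alpha-V$ and $Y\cdot\nu=\eta V+\beta+\p_\nu\eta$. The terms of $\mathcal B+\mathcal C$ that contain $\p_tQ$ are therefore
\[
-\eta|\sfv-V\sfa|^2+(\sfv-V\sfa):\big(-\eta V(\sfa+\sfb)-\p_\nu\eta\,\sfc+\eta\alpha\sfb-\beta\sfa-Y^\top\cdot\sfw\big).
\]
This equals the last line of \eqref{I} plus
\begin{equation}\label{rest1}
\eta V(V-\alpha)\,\sfa:\sfb+V\p_\nu\eta\,\sfa:\sfc+V\beta|\sfa|^2+VY^\top\cdot(\sfa:\sfw).
\end{equation}
The remaining terms of $\mathcal B+\mathcal C$ are
\[
(\p_t\eta+\dv X)\hat e-\ve\sum_{i,j}\p_iX_j\,\p_iQ:\p_jQ+Z\cdot\nabla\psi .
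\]
Split the derivatives of $Q$ into normal and tangential parts, and write $\sfb:\sfw=\sfa:\sfw-\sfc:\sfw$. We obtain the first line of \eqref{I} plus
\begin{equation}\label{rest2}
-\p_\nu(X\cdot\nu)\,\sfa:\sfc+(X\cdot\nu)\Delta d\;\sfa:\sfb+\big(\eta\nabla V+X^\top\Delta d-\nabla^\top(X\cdot\nu)\big)\cdot(\sfa:\sfw).
\end{equation}
Now insert $X\cdot\nu=\eta V+\beta$, $\Delta d=\alpha-V$ and $Y^\top=X^\top+\nabla^\top\eta$. The sum of \eqref{rest1} and \eqref{rest2} becomes the second line of \eqref{I}.
\end{proof}

\section{The energy near the interface}\label{sec:slab}

This section makes no use of the lines $\Gamma_t$.

\begin{prop}\label{slab}
For all $t\in[0,T]$,
\[
\int_0^t\!\!\int\theta_\ell\,\hat e\le C\int_0^t\!\!\int\theta_\ell\,G+C\ve .
\]
\end{prop}

\begin{proof}
By \eqref{S} with $g=1$, it suffices to prove that
\begin{equation}\label{goal}
\int_0^t\!\!\int\theta_\ell\,\sfa:\sfc\le\frac12\int_0^t\!\!\int\theta_\ell\,\hat e+C\int_0^t\!\!\int\theta_\ell\,G+C\ve .
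\end{equation}
Times smaller than $2\ve^2$ contribute $O(\ve^2)$ to the left-hand side, by \eqref{unw}. In Steps 1--4 we fix a later time, so the derivative bounds of Lemma \ref{maxpr} are available.

\emph{Step 1: Reduction to normal segments.} From $|\sfa|^2+|\sfb|^2=2\,\sfa:\sfb+|\sfc|^2$ we get
\begin{equation}\label{crude}
|\sfa:\sfc|\le\p_\nu\psi+|\sfc|^2 .
\end{equation}
Multiply this by $\theta_\ell(1-\theta_{\ell/2})$ and use \eqref{ibp} and \eqref{loc}. It follows that the set $\{|d|\ge\ell\}$ contributes at most $2\int\theta_\ell G+C\ve$ to $\int\theta_\ell\,\sfa:\sfc$.

On $\{|d|\le\ell\}$ we use the coordinates $x=y+\ve z\nu(y)$, with $y\in I_t$ and $|z|\le R:=\ell/\ve$. A prime denotes $\p_z$, and $\hn$ and $\hdiv$ are $\ve$ times the gradient and the divergence on $I_t$. Put
\[
\sfu=Q'-p(Q),\qquad\mathcal D(y)=\int_{-R}^RQ':\sfu\,dz,\qquad\mathcal G(y)=\int_{-R}^R\Big(\frac12|\sfu|^2+F_b(Q)\Big)dz .
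\]
The volume element is $(1+O(|d|))\,\ve\,dz\,dy$. By \eqref{R} and \eqref{crude},
\begin{equation}\label{D}
\int_{\{|d|\le\ell\}}\sfa:\sfc=\int_{I_t}\mathcal D+O(\ve),\qquad\int_{I_t}\mathcal G\le2\int\theta_\ell G,\qquad|\mathcal D|\le\sigma+2\mathcal G .
\end{equation}
In these coordinates \eqref{flow} reads
\begin{equation}\label{eqz}
Q''-\nabla F(Q)+\hdiv(M\hn Q)=S,\qquad|S|\le\ve^2|\p_tQ|+C\ve^2|\nabla Q| .
\end{equation}
Here $M(y,z)$ is the inverse metric of the parallel surface. It satisfies $|M-\mathrm{Id}|\le C\ell$ and $|\hn M|\le C\ve$. By \eqref{unw},
\begin{equation}\label{Ssmall}
\int_0^T\!\!\int_{I_t}\int_{-R}^R|S|^2\,dz\,dy\,dt\le C\ve^2 .
\end{equation}

\emph{Step 2: Good segments.} Fix a small constant $c_0\le1/10$ and let $\mathcal S(y)=\max_{|z|\le R}(|\sfu|+F_b(Q))$. Note that $|\rho'-W(\rho)|\le|\sfu|$ almost everywhere. So if $\mathcal S(y)\le c_0$, then
\begin{equation}\label{mono}
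\rho'\ge1/20\quad\text{wherever }1/4\le\rho\le3/4 .
\end{equation}
Let $\zeta(y)=\zeta_1(\mathcal S(y))\,\zeta_2(\rho(y,R/2))$, where $\zeta_1,\zeta_2$ are Lipschitz with values in $[0,1]$ and
\[
\zeta_1=1\text{ on }[0,c_0/2],\quad\zeta_1=0\text{ on }[c_0,\infty),\qquad\zeta_2=0\text{ on }[0,2/3],\quad\zeta_2=1\text{ on }[3/4,1].
\]
By Lemma \ref{maxpr}, $|\hn\zeta|\le C$.

If $\mathcal S(y)\ge c_0/2$, then $\mathcal G(y)\ge c$, because $\sfu$ and $F_b(Q)$ are uniformly Lipschitz in $z$. If $\mathcal S(y)<c_0/2$ and $\rho(y,R/2)<3/4$, then \eqref{mono} gives $\rho\le3/4$ for all $z\le R/2$. By the second bound in \eqref{loc}, the latter happens only on a set of area $C\ve$. Hence
\begin{equation}\label{bad}
\HH^2(\{\zeta<1\})+\int_{I_t}|\hn\zeta|\le C\int_{I_t}\mathcal G+C\ve .
\end{equation}

Let $\zeta(y)>0$. By \eqref{iso} and \eqref{mono} there is exactly one $h(y)$ with $\rho(y,h(y))=1/2$, and $|h|\le R/2$. For $c_0$ small, \eqref{Fb} shows that $2Q(y,h(y))$ has a unique nearest point $N(y)\in\N$. By the implicit function theorem and Lemma \ref{maxpr}, $h$ and $N$ are smooth on $\{\zeta>0\}$ and
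\begin{equation}\label{K}
\mathcal K:=|\hn h|+|\hn N|+|\hn^2h|+|\hn^2N|\le C\big(|\hn Q|+|\hn^2Q|\big)(y,h(y))\le C .
\end{equation}

\emph{Step 3: Expansion on a good segment.} Fix $y$ with $\zeta(y)>0$, and translate $z$ so that $h=0$. Put $\varphi_0=\rho-\gamma$ and $\varphi=Q-\gamma N$. Then $\varphi_0(0)=0$ and
\[
\varphi_0'=(1-\rho-\gamma)\varphi_0+O(|\sfu|).
\]
The coefficient is at most $\frac12-\gamma$ for $z\ge0$ and at least $\frac12-\gamma$ for $z\le0$. Hence $|\varphi_0|$ is bounded by the convolution of $|\sfu|$ with $Ce^{-|z|/4}$, and $\int\varphi_0^2\,dz\le C\mathcal G$.

On $[0,1]$ we have $\rho\ge1/2$ and $|\omega'|\le2|\sfu|$. With \eqref{Fb} this gives $|\varphi(0)|^2=\frac14\dist^2(\omega(0),\N)\le C\mathcal G$. Next,
\begin{equation}\label{pexp}
p(Q)=\gamma'N+(1-\gamma)\varphi-\varphi_0Q,
\end{equation}
so that $(\varphi/\gamma)'=(\sfu-\varphi_0Q)/\gamma$. Integrating from $0$, we find that the squared $L^2$ norm of $\varphi$ on $\{z\le0\}$ is at most $C\mathcal G$, and that $|\varphi|^2\le C(1+z)\mathcal G$ for $z\ge0$. In summary,
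\begin{equation}\label{phi}
\int\big(\varphi_0^2+(1-\gamma)^{1/2}|\varphi|^2\big)dz\le C\mathcal G .
\end{equation}
Note that $(1+|z|)\gamma'\le C(1-\gamma)^{1/2}$.

By \eqref{pexp} and \eqref{phi}, $\mathcal D=\int\gamma'N:\sfu\,dz+O(\mathcal G)$. Taylor expansion of $p$ at $\gamma N$ gives
\[
N:\sfu=N:\varphi'-(1-2\gamma)N:\varphi+O(|\varphi|^2).
\]
We integrate by parts and use $\gamma''=(1-2\gamma)\gamma'$. The boundary terms are exponentially small, since $|h|\le R/2$. Thus
\[
\mathcal D=-2\int\gamma''N:\varphi\,dz+O(\mathcal G+\ve).
\]
On the other hand, by \eqref{hess},
\[
N:(Q''-\nabla F(Q))=N:\varphi''-f''(\gamma)N:\varphi+O(|\varphi|^2).
\]
The function $\Xi(z)=z\gamma'(z)$ satisfies $\Xi''-f''(\gamma)\Xi=2\gamma''$. Multiplying the last identity by $\Xi$ and integrating by parts twice, we conclude that
\begin{equation}\label{key}
\mathcal D=-\int\Xi\,N:(Q''-\nabla F(Q))\,dz+O(\mathcal G+\ve).
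\end{equation}

\emph{Step 4: Integration over the interface.} We undo the translation, and set $A=\Xi(z-h)N$ and $P=\gamma(z-h)N$, so that $Q=P+\varphi$. We have
\[
|\hn A|+|\hn^2A|\le C\mathcal K\,(1+|z-h|)\,\gamma'(z-h).
\]
Insert \eqref{eqz} into \eqref{key}, multiply by $\zeta$, and integrate over $I_t$. We integrate by parts in $y$ once, and once more in the term containing $\hn\varphi$. This yields
\begin{align*}
\int_{I_t}\zeta\mathcal D\le{}&-\int_{I_t}\zeta\int_{-R}^RM\hn A:\hn P\,dz+\int_{I_t}\zeta\int_{-R}^R\big(\hdiv(M\hn A):\varphi-A:S\big)dz\\
&+C\int_{I_t}\big(|\hn\zeta|+\mathcal G\big)+C\ve .
\end{align*}
The first term has a sign. Indeed, $N:\hn N=0$, and
\[
\int_\R\Xi'\gamma'\,dz=\frac12\int_\R\gamma'^2\,dz>0,\qquad\int_\R\Xi\gamma\,dz=\int_\R z\gamma'\Big(\gamma-\frac12\Big)dz>0 .
\]
Hence
\[
\int_{-R}^RM\hn A:\hn P\,dz\ge(c-C\ell)\big(|\hn h|^2+|\hn N|^2\big)\ge0 .
\]
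By \eqref{phi}, the term containing $\varphi$ is at most $C\int_{I_t}\zeta\mathcal K\sqrt{\mathcal G}$. On $\{\zeta<1\}$ we use \eqref{bad} and the last bound in \eqref{D}. For any $\lambda>0$ we arrive at
\begin{equation}\label{almost}
\int_{I_t}\mathcal D\le\lambda\int_{I_t}\zeta\mathcal K^2+C_\lambda\int_{I_t}\mathcal G+C\Big(\int_{I_t}\int_{-R}^R|S|^2\Big)^{1/2}+C\ve .
\end{equation}

\emph{Step 5: Conclusion.} Differentiate \eqref{flow} and use Lemma \ref{maxpr} for the commutator with the tangential projection. For $t\ge\ve^2$ the field $w=\ve\nabla^\top Q=\sqrt\ve\,\sfw$ satisfies
\[
\ve^2(\p_t-\Delta)w+\nabla^2F(Q)w=O(\ve).
\]
Let $x=y+\ve h(y)\nu(y)$. By \eqref{K} and interior estimates at scale $\ve$,
\[
\mathcal K(y,t)^2\le C\big(|w|^2+\ve^2|\nabla w|^2\big)(x,t)+C\ve^2\le C\ve^{-4}\int_{t-\ve^2}^t\int_{B_\ve(x)}|\sfw|^2+C\ve^2 .
\]
These cylinders lie in $\{|d|\le\ell\}$. A given point belongs to them only for a set of $(y,t)$ of measure $C\ve^4$. Therefore
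\[
\int_{2\ve^2}^t\int_{I_s}\zeta\mathcal K^2\,dy\,ds\le C\int_0^t\!\!\int\theta_\ell\,\hat e+C\ve^2 .
\]
Now integrate \eqref{almost} in time, use \eqref{Ssmall}, and choose $\lambda$ small. Together with Step 1 this proves \eqref{goal}.
\end{proof}

\section{The weighted modulated energy inequality}\label{sec:weight}

We first construct the weight. Prolong $\Gamma_t$ smoothly, in space and time, a little beyond its endpoints to a curve $\tilde\Gamma_t$. In a small neighborhood of $\Gamma_t$ let $\pi$ be the nearest point projection onto $\tilde\Gamma_t$, and put $y=x-\pi(x)$ and $\tilde r=|y|$. The unit tangent $\tau$ and the curvature $k$ are extended by composition with $\pi$. Note that $\p_\tau\tilde r^2=0$. Set
\[
\eta=\tfrac12\zeta\,\tilde r^2+1-\zeta,
\]
where $\zeta$ is a cut-off function that is supported in this neighborhood and equals $1$ near $\Gamma_t$. Since $\tilde\Gamma_t$ crosses $I_t$ transversally, and only at $\p\Gamma_t$,
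\begin{equation}\label{etar}
\eta\le Cr^2,\qquad r^2\le C\big(\eta+(d^-)^2\big),\qquad d^-=\max(-d,0).
\end{equation}
Near $\Gamma_t$ we have the standard formulas (cf.\ \cite{AS})
\begin{equation}\label{eta}
\nabla\eta=y,\qquad\nabla^2\eta=I_3-\frac{\tau\otimes\tau}{1-k\cdot y},\qquad\p_t\eta=-\tilde k\cdot y,
\end{equation}
where $\tilde k$ is the normal velocity of $\tilde\Gamma_t$ at $\pi(x)$. By \eqref{csf}, $|\tilde k-k|\le Cd^-(\pi(x))$, and this is at most $C\tilde r$ if $d(x)\ge0$. Thus, near $\Gamma_t$,
\begin{equation}\label{heat}
\p_t\eta-\Delta\eta=-2+O(\tilde r),\qquad\text{and}\qquad\p_t\eta-\Delta\eta=-2+O(\tilde r^2)\ \text{ if }d\ge0 .
\end{equation}
The right angle condition enters through the following estimates near an endpoint, where we orient $\tau$ along $\nu$:
\begin{equation}\label{angle}
|\nu-\tau|+|\nabla^2\eta\,\nu|\le C(\tilde r+|d|),\qquad|\p_\nu\eta|=|y\cdot(\nu-\tau)|\le C\tilde r(\tilde r+|d|).
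\end{equation}

\begin{lemma}\label{correction}
Let $j\in\{1,2\}$, and let $u$ be a smooth function on $\bigcup_tI_t\times\{t\}$ with $|u|\le Cr^j$. There is a smooth compactly supported field $Y$ with $Y\cdot\nu=u$ on $I_t$ and $|Y|\le C\eta^{j/2}$, such that near $\Gamma_t$
\[
Y=q\tau,\qquad|q|+|\p_\tau q|+\tilde r|\nabla q|\le C\tilde r^j .
\]
\end{lemma}

\begin{proof}
Near an endpoint, let $q=u/(\tau\cdot\nu)$ on $I_t$, and extend $q$ constantly along the integral curves of $\tau$. These curves cross $I_t$ transversally and preserve $\tilde r$, so $q$ is smooth and vanishes to order $j$ on $\tilde\Gamma_t$. Near the other points of $I_t$ take $u\nu$, with $u$ extended arbitrarily. Glue these fields with cut-off functions that add up to $1$ on $I_t$, choosing those of the second kind to vanish near $\tilde\Gamma_t$.
\end{proof}

By \eqref{angle}, the lemma applies with $j=2$ to $u=\eta V+\p_\nu\eta$. We fix the resulting field $Y$ and put $X=Y-\nabla\eta$. Then $\beta=X\cdot\nu-\eta V$ vanishes on $I_t$. We also fix $\delta_1>0$ so small that $\eta=\frac12\tilde r^2$ and $Y=q\tau$ on $\mathcal U=\{r<\delta_1\}$.

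\begin{prop}\label{weighted}
We have
\begin{equation}\label{west}
\sup_t\int\eta\,m+\int_0^T\!\!\int\big(\eta|\sfv|^2+\theta_\ell\,\hat e\big)+\int_0^T\!\!\int_{\mathcal U\cap\{d>0\}}(1-\theta_\ell)\,\ve|\p_\tau Q|^2\le C\ve .
\end{equation}
\end{prop}

\begin{proof}
We use Lemma \ref{identity} with $\vartheta=\theta_\ell$ and estimate the terms in \eqref{id}. The term $\mathcal J$ is handled by \eqref{J}.

\emph{The bulk term.} Since $|Y|\le C\eta$,
\[
\mathcal B\le(\p_t\eta-\Delta\eta+\dv Y)e+\ve\sum_{i,j}(\p_{ij}\eta-\p_iY_j)\,\p_iQ:\p_jQ-\frac\ve2\eta|\p_tQ|^2+C\eta e .
\]
In $\mathcal U$ we have $\dv Y=O(\eta)$ and $\p_iY_j=\p_iq\,\tau_j+O(\eta)$. By \eqref{eta} and \eqref{heat}, in $\mathcal U\cap\{d\ge0\}$ the first two terms are at most
\[
-2e+\ve|\nabla Q|^2-\ve|\p_\tau Q|^2+C\tilde r\,\ve|\nabla Q||\p_\tau Q|+C\eta e\le-\frac\ve2|\p_\tau Q|^2+C\eta e .
\]
On $\{d\ge0\}\setminus\mathcal U$ we have $\eta\ge c$ by \eqref{etar}. On $\{d\le-\ell\}$ we have $e\le C\ve^3$ by \eqref{iso}. Therefore, wherever $|d|\ge\ell$,
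\begin{equation}\label{Best}
\mathcal B\le-\frac14\eta|\sfv|^2-\frac\ve2|\p_\tau Q|^2\,\mathbf 1_{\mathcal U\cap\{d>0\}}+C\eta e+C\ve^3 .
\end{equation}

\emph{The layer term.} Let $g$ be equal to $-\p_\nu\beta$ on $I_t$ and constant along the normals. We claim that on $\{|d|\le2\ell\}$,
\begin{equation}\label{Iest}
\mathcal I\le-\frac12\eta|\sfv|^2-2G+C\sqrt\eta\,\hat e+g\,\sfa:\sfc+C\mathcal R,\qquad|g|\le C(\sqrt\eta+|d|).
\end{equation}
Since $\alpha$ and $\beta$ vanish on $I_t$, the second line of \eqref{I} equals $g\,\sfa:\sfc+O(\mathcal R)$. Outside $\mathcal U$ we have $\eta\ge c$, so there \eqref{Iest} follows from Young's inequality and $G\le\hat e$.

In $\mathcal U$, \eqref{eta} and \eqref{heat} give
\[
\p_t\eta+\dv X=-2+O(\tilde r),\qquad-\sum_{i,j}\p_iX_j\,\sfw_i:\sfw_j\le(1+C\tilde r)|\sfw|^2 .
\]
By \eqref{angle}, $|Z|\le C(\tilde r+|d|)$. As $-2\hat e+|\sfw|^2=-2G$, the first line of \eqref{I} is at most $-2G+C\tilde r\hat e+C\mathcal R$.

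The smooth function $\beta$ vanishes on $I_t$ and on $\tilde\Gamma_t\cap\mathcal U$. So $\beta/d$ is smooth and vanishes on $\tilde\Gamma_t\cap\mathcal U$. This gives $|\beta|\le C\tilde r|d|$ and the bound for $g$. With \eqref{angle}, the factor multiplying $\sfv$ in the last line of \eqref{I} is at most $C\tilde r(\tilde r\sqrt{\hat e}+|d|\sqrt e)$. That line is therefore bounded by $-\frac12\eta|\sfv|^2+C\eta\hat e+Cd^2e$. This proves \eqref{Iest}.

\emph{Conclusion.} Let $\mathcal E(t)=\int\eta(\theta_\ell\hat e+(1-\theta_\ell)e)$. By \eqref{equiv}, \eqref{etar} and \eqref{data2}, $\mathcal E(0)\le C\ve$. We integrate \eqref{id} in time and use \eqref{Best}, \eqref{Iest}, \eqref{R} and \eqref{J}. By \eqref{S}, the term $g\,\sfa:\sfc$ may be replaced by $g\hat e$. We obtain
\begin{multline*}
\mathcal E(t)+\int_0^t\!\!\int\Big(\frac14\eta|\sfv|^2+2\theta_\ell G+\frac\ve2(1-\theta_\ell)|\p_\tau Q|^2\mathbf 1_{\mathcal U\cap\{d>0\}}\Big)\\
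\le C\ve+C\int_0^t\mathcal E+C\int_0^t\!\!\int\theta_\ell\sqrt\eta\,\hat e .
\end{multline*}
Write $C\sqrt\eta\le\lambda+C_\lambda\eta$. By Proposition \ref{slab}, we can fix $\lambda$ so small that
\[
\lambda\int_0^t\!\!\int\theta_\ell\,\hat e\le\int_0^t\!\!\int\theta_\ell\,G+C\ve .
\]
The last integral is absorbed on the left. Gronwall's inequality, \eqref{equiv} and a second application of Proposition \ref{slab} give \eqref{west}.
\end{proof}

\begin{remark}
Near an endpoint, $g=-k\cdot y+O(\tilde r^2)$ on $I_t$, and $k$ is the velocity with which the endpoint slides along the interface. This is the term described in the introduction.
\end{remark}

\section{Convergence to the harmonic map heat flow and to the moving lines}\label{sec:conv}

\begin{proof}[Proof of Theorem \ref{main}, parts {\rm(i)} and {\rm(ii)}]
By \eqref{unw} and \eqref{iso}, $\int(d^-)^2m\le C\ell^2\kappa+C\ve^3\le C\ve$. So (i) follows from \eqref{etar}, \eqref{west} and \eqref{loc}.

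For (ii) we follow \cite{LL}. By \eqref{coerc} and \eqref{west}, $\nabla Q_\ve$ is bounded in $L^\infty_tL^2_x$ and $\p_tQ_\ve$ is bounded in $L^2_tL^2_x$ on compact subsets of $\{d>0,\ r>0,\ 0\le t\le T\}$. We use the Aubin--Lions lemma, the bound $|Q_\ve|\le1$ and \eqref{iso}. They yield a subsequence converging in $C([0,T];L^2(\Omega))$ to a limit of the form $\chi N$. Since $\int F(Q_\ve)\le C\ve$ and $\psi_\ve\to\sigma\chi$, the map $N$ takes values in $\N$.

Because $\nabla F(Q)$ commutes with $Q$, we have the conservation law of Chen \cite{YC} and Shatah \cite{Sha},
\begin{equation}\label{cons}
[\p_tQ_\ve,Q_\ve]=\sum_i\p_i[\p_iQ_\ve,Q_\ve].
\end{equation}
The matrix $\sfb$ also commutes with $Q$, so $[\sfa,Q]=[\sfc,Q]$. By \eqref{coerc},
\[
\ve|[\nabla Q_\ve,Q_\ve]|^2\le Cm,\qquad\ve|[\p_tQ_\ve,Q_\ve]|^2\le C(m+|\sfv|^2).
\]
By \eqref{west}, the commutators are bounded in $L^2$ with the weight $\eta$, across the interface. On each set $\{\eta\ge c\}$ they converge weakly, and by the local convergence off $I_t$ their limits are $\chi[\p_iN,N]$ and $\chi[\p_tN,N]$. For maps into $\N$ one has $|[\p N,N]|^2=\frac32|\p N|^2$. The integrability statement in (ii) now follows from lower semicontinuity and \eqref{etar}.

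Given $\Phi$ as in (ii), we multiply it by a cut-off function that equals $1$ on $\{d\ge0\}$. By \eqref{etar}, we can arrange that the product is supported in $\{\eta\ge c\}$ and away from $\p\Omega$. Testing \eqref{cons} with it and letting $\ve\to0$ gives \eqref{hmf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part {\rm(iii)}]
Parametrize a compact interior arc of $\Gamma'_s$ smoothly for $s\in[0,t]$, and use polar coordinates in the normal planes. By (ii) and Fubini's theorem, for almost every small circle the map $N$ is of class $H^1$ on the cylinder swept out during $[0,t]$, and its two end loops are in $H^1(\mathbb S^1)$. Extend it constantly in time beyond the ends and mollify. The cylinder is two-dimensional, so by Poincar\'e's inequality the mollified maps are uniformly close to $\N$; this is the argument of Schoen and Uhlenbeck \cite{SU}. Projecting onto $\N$, we see that the end loops are homotopic. Thus $\Gamma_t'$ is a half-integer line.

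Fix $t>0$, a compact interior arc of $\Gamma'_t$, and small numbers $r_1,\lambda>0$. Consider the normal circles with radii in $(r_1,2r_1)$. On their union, $Q_\ve$ is bounded in $H^1$ and converges to $N$ in $L^2$. On each circle, $\|u\|^2_{L^\infty}\le C\|u\|_{L^2}\|u\|_{H^1}$. Hence, for all centers outside a set of length $o(1)$, there is a normal disc $D$ with radius in $(r_1,2r_1)$ such that $N$ is non-contractible on $\p D$ and
\[
|Q_\ve-N|<\lambda/2\ \text{ on }\p D,\qquad\int_{\p D}|\nabla Q_\ve|^2\le\sqrt L .
\]
If the largest eigenvalue of $Q_\ve$ were simple throughout $D$, its eigenline would extend a non-contractible loop to the disc. This is impossible, and the statement about eigenvalues follows.

For \eqref{lower} we use the ball construction of Jerrard \cite{Jer} and Sandier \cite{San}, as in \cite{Can}. We claim that
\begin{equation}\label{disc}
\frac1\ve\int_De\ge(1-C\lambda)\frac{3\pi}4L-o(L).
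\end{equation}
We may assume that the left-hand side is at most $L^2$. Since $|\nabla Q_\ve|\le C/\ve$, we have $F\ge c_\lambda$ within distance $c_\lambda\ve$ of the set $\{\dist(Q_\ve,\N)=\lambda\}\cap D$. This set is therefore covered by disjoint closed discs with total radius at most $C_\lambda\ve L^2$. Extend $Q_\ve$ constantly along rays to the concentric disc $3D$; this adds $O(\sqrt L)$ to the Dirichlet energy. The complement of the small discs is connected, so $\dist(Q_\ve,\N)<\lambda$ on it. The projection $\hat Q$ of $Q_\ve$ onto $\N$ is defined there, and $|\nabla\hat Q|\le(1+C\lambda)|\nabla Q_\ve|$.

Dilate all the discs by a common factor, merging those that touch without changing the sum of the radii, until this sum is $r_1$. They stay in $3D$. At each stage $\hat Q$ is non-contractible on at least one boundary circle, because it is so on $\p(3D)$. A non-contractible loop in $\N$ has length at least $\sqrt3\pi$. So on such a circle, of radius $s$, the integral of $\frac12|\nabla\hat Q|^2$ is at least $3\pi/(4s)$. In total we obtain
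\[
\frac12\int|\nabla\hat Q|^2\ge\frac{3\pi}4\log\frac{r_1}{C_\lambda\ve L^2},
\]
which proves \eqref{disc}.

By \eqref{equiv}, $\int\phi\,m=\int\phi\,e+O(\ve)$ for $\phi\in C^\infty_c(\Omega^+(t))$. The discs $D$ are disjoint, and the volume element is $1+O(r_1)$. We integrate \eqref{disc} along the arc, let $\lambda,r_1\to0$, and exhaust $\Gamma'_t$ by arcs. Since $m\ge0$, this gives \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part {\rm(iv)}]
By \eqref{unw} and \eqref{sharpdata}, $\int m\le C\ve L$ for all times. Choose a smooth function $\omega_0$ on $\tilde\Gamma_t$ with $\omega_0\,\tau\cdot\nu=V$ at the endpoints of $\Gamma_t$. It is the tangential velocity of the endpoints, so
\[
\frac d{dt}\HH^1(\Gamma_t)=\int_{\Gamma_t}\varkappa\,d\HH^1,\qquad\varkappa:=\p_\tau\omega_0-|k|^2 .
\]
We extend $\omega_0$ by composition with $\pi$, and $\varkappa$ smoothly to $\overline\Omega$. Let $X^0$ be a smooth compactly supported field that equals $2k+\omega_0\tau+(k\cdot y)k$ near $\Gamma_t$. Then $V-X^0\cdot\nu$ vanishes at the endpoints. By Lemma \ref{correction} with $j=1$, we can correct $X^0$ to a field $X$ with $X\cdot\nu=V$ on $I_t$, by adding a field that has the form $q\tau$ near $\Gamma_t$.

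We apply Lemma \ref{identity} with this $X$, with the constant weight $1$, and with $\vartheta=\theta_\ell$. As before, $\mathcal I\le C\hat e+g\,\sfa:\sfc+C\mathcal R$ with a smooth $g$ that is constant along the normals. By \eqref{S}, \eqref{R}, \eqref{J} and \eqref{west}, the terms $\mathcal I$ and $\mathcal J$ contribute at most $C\ve$. Next,
\[
\mathcal B\le\nabla X:\mathbb T+\frac\ve4|X\cdot\nabla Q|^2 .
\]
Near $\Gamma_t$ we have $\dv X=\varkappa+O(r)$, because $\p_\tau k\cdot\tau=-|k|^2$ on $\Gamma_t$. Up to errors of the size $\ve|\nabla Q||\p_\tau Q|+re$, both $\ve\sum_{i,j}\p_iX_j\,\p_iQ:\p_jQ$ and $\frac\ve4|X\cdot\nabla Q|^2$ equal $\ve|k\cdot\nabla Q|^2$, so they cancel. Hence on $\{d>0\}$,
\[
\mathcal B\le\varkappa e+Cre+C\ve|\nabla Q||\p_\tau Q|\,\mathbf 1_{\mathcal U},
\]
while $\mathcal B\le Ce\le C\ve^3$ on $\{d\le-\ell\}$.

By \eqref{equiv}, $\int(1-\theta_\ell)e\le C\ve L$. So by \eqref{west} and the Cauchy--Schwarz inequality, the last two terms in the bound for $\mathcal B$ contribute $O(\ve\sqrt L)$. Using \eqref{equiv} and \eqref{west} once more, we get
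\begin{equation}\label{upper}
\int m(\cdot,t)\le\int m(\cdot,0)+\int_0^t\!\!\int\varkappa\,m+C\ve\sqrt L .
\end{equation}

Along the subsequence of (ii), define
\[
\Lambda(t)=\limsup_{\ve\to0}\frac1{\ve L}\int m(\cdot,t)-\frac{3\pi}4\HH^1(\Gamma_t).
\]
Let $t>0$. By \eqref{lower}, any weak limit point of $m(\cdot,t)/(\ve L)$ is the sum of $\frac{3\pi}4\HH^1|_{\Gamma_t}$ and a non-negative measure of mass at most $\Lambda(t)$. In particular $\Lambda(t)\ge0$, and
\[
\limsup_{\ve\to0}\frac1{\ve L}\int\varkappa\,m\le\frac{3\pi}4\frac d{dt}\HH^1(\Gamma_t)+C\Lambda(t).
\]
Divide \eqref{upper} by $\ve L$, and use Fatou's lemma and \eqref{sharpdata}. This gives $\Lambda(t)\le C\int_0^t\Lambda$. So $\Lambda=0$ on $(0,T]$, and $\frac{3\pi}4\HH^1|_{\Gamma_t}$ is the only limit point.
\end{proof}

\end{document}
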